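\documentclass[11pt,letterpaper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[margin=1.08in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{question}{Question}

\newcommand{\PP}{\mathbf P}
\newcommand{\CC}{\mathbf C}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\RR}{\mathbf R}
\newcommand{\cX}{\mathcal X}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\OO}{\mathcal O}
\newcommand{\ddc}{dd^c}
\newcommand{\D}{\Delta}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Exact extension of semipositive metrics]
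{Exact extension of semipositive metrics on adjoint bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
P\u{a}un asked whether a semipositive singular metric on the central fibre
of a smooth family extends to the total space. Qin showed that for a general
line bundle it need not. We answer the question affirmatively for canonical
and adjoint bundles in smooth projective families: every semipositive metric
is the exact restriction of a semipositive metric on the whole family. The
extension satisfies an $L^1$ estimate of Ohsawa--Takegoshi type with the
optimal constant. No bigness, nefness or abundance is assumed. More
generally, under one integrability hypothesis, a metric extends exactly if
and only if its integrable adjoint sections extend. For an arbitrary line
bundle we deduce a numerical criterion for extending strictly positive
metrics, which holds at all but countably many fibres.
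\end{abstract}

\subjclass[2020]{Primary 32U05; Secondary 32D15, 32L05, 32U40, 14D06.}
\keywords{Singular Hermitian metric, metric extension, adjoint bundle,
Ohsawa--Takegoshi theorem.}

\maketitle

\section{Introduction}\label{sec:introduction}

Analytic proofs of the invariance of plurigenera construct a semipositive
metric on the canonical bundle of a family which is no more singular, on the
central fibre, than a given metric. This is enough to extend sections. It
leaves open whether the given metric is itself a restriction. The following
problem of P\u{a}un appears in the list of Dinew, Guedj and Zeriahi
\cite[Question~38]{DGZ}.

\begin{question}[P\u{a}un]
Consider a smooth family of compact K\"ahler manifolds over a disc and a
pseudoeffective line bundle $L$ on its total space. Is every semipositive
singular metric on $L$ over the central fibre the restriction of a
semipositive singular metric on $L$?
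\end{question}

Qin \cite{Qin} recently gave a counterexample on a family of rational
surfaces. He observed that a metric cannot extend, even up to singularity
type, if one of its integrable adjoint sections does not extend. We prove a
converse to this obstruction and use it to answer the question for canonical
and adjoint bundles.

We first fix conventions. A \emph{family} is a proper holomorphic submersion
$p\colon\cX\to\D$ onto the unit disc, with connected fibres $X_t$ of
dimension $n$. We write $K=K_{\cX}$ and $L_t=L|_{X_t}$, and identify
$K|_{X_t}$ with $K_{X_t}$ by means of $dt$. The family is \emph{projective}
if it embeds in $\PP^N\times\D$ over $\D$. In that case $H$ denotes the
pullback of $\OO(1)$.

A metric $e^{-\varphi}$ on a line bundle or $\QQ$-line bundle is identified
with its \emph{weight} $\varphi$. It is semipositive when $\varphi$ is
plurisubharmonic (psh), and psh weights are never identically $-\infty$,
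although their restrictions may be. An \emph{exact extension} of a psh weight
$\varphi$ on $L_0$ is a psh weight $\Phi$ on $L$ with $\Phi=\varphi$ at every
point of $X_0$. A weight $\chi$ on a canonical bundle defines a measure
$e^\chi$, whose density in local coordinates is $e^\chi$ with respect to
Lebesgue measure.

\begin{maintheorem}\label{thm:adjoint}
Let $p\colon\cX\to\D$ be a projective family and let $L=K+F+G$. Here $F$ is a
line bundle with a psh weight $\psi_F$ such that $e^{-\psi_F}$ is locally
integrable on $X_0$, and $G$ is a $\QQ$-line bundle with a locally bounded
psh weight $\psi_G$. Put $\psi=\psi_F+\psi_G$. Then for every psh weight
$\varphi$ on $L_0$ there is a psh weight $\Phi$ on $L$ over all of $\cX$ with
\begin{equation}\label{eq:main}
 \Phi|_{X_0}=\varphi,\qquad
 \int_{\cX}e^{\Phi-\psi}\leq\pi\int_{X_0}e^{\varphi-\psi}.
\end{equation}
For $L=K$ and $\psi=0$, the same holds if $\cX$ is only assumed K\"ahler and
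$X_0$ has a good minimal model.
\end{maintheorem}

In particular, in a projective family every closed positive current in
$c_1(K_{X_0})$ is the restriction of a closed positive current in $c_1(K)$.
The constant $\pi$ cannot be lowered: for a product family with $\psi$
independent of $t$, the submean inequality gives the reverse estimate.

The projective case follows from a criterion for a single metric on an
arbitrary bundle. Fix a smooth weight $\phi_H$ on $H$ whose curvature
$\omega$ is a K\"ahler form on $\cX$. Let $A$ be a sufficiently large
multiple of $H$, as in Lemma~\ref{lem:bergman}, and let $\cI(\cdot)$ denote
the multiplier ideal.

\begin{maintheorem}\label{thm:criterion}
Let $p\colon\cX\to\D$ be a projective family, $L$ a $\QQ$-line bundle, and
$\psi$ a psh weight on $L-K$. Let $\varphi$ be a psh weight on $L_0$ with
$\int_{X_0}e^{\varphi-\psi}<\infty$. The following are equivalent.
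\begin{enumerate}
\item[(a)] On some neighbourhood of $X_0$ there is a psh weight $\Psi$ on $L$
with $\Psi|_{X_0}\geq\varphi-C$ for a constant $C$.
\item[(b)] For every $m\geq1$ such that $mL$ is a line bundle, every section
in
\[
 H^0\bigl(X_0,(mL+A)|_{X_0}\otimes\cI((m-1)\varphi+\psi|_{X_0})\bigr)
\]
extends to a section of $mL+A$ on $\cX$.
\item[(c)] There is a psh weight $\Phi$ on $L$ over $\cX$ satisfying
\eqref{eq:main}.
\end{enumerate}
\end{maintheorem}

Condition (a) is the one that fails in Qin's example. It does not imply exact
extension in general, so the integrability hypothesis is needed
(Proposition~\ref{prop:domination}). It does imply exact extension near
$X_0$, for every $L$, if $-K$ has a psh weight $\chi$ with $e^{-\chi}$
locally integrable on $X_0$. Indeed one can then take $\psi=\Psi+\chi$ over a
smaller disc. This applies to projective families of Calabi--Yau manifolds.

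For strictly positive metrics no auxiliary weight $\psi$ has to be given, and
the obstruction is numerical.

\begin{maintheorem}\label{thm:volume}
Let $L$ be any line bundle on a projective family. The following are
equivalent.
\begin{enumerate}
\item[(i)] For every rational $\varepsilon>0$, the function
$t\mapsto\vol((L-\varepsilon H)_t)$ attains its minimum at $0$.
\item[(ii)] Whenever $0<\varepsilon'<\varepsilon$, every psh weight $\varphi$
on $L_0$ with $\ddc\varphi\geq\varepsilon\omega$ has an exact extension
$\Phi$ to a neighbourhood of $X_0$ with $\ddc\Phi\geq\varepsilon'\omega$.
\end{enumerate}
Both statements hold at all but countably many fibres of the family.
\end{maintheorem}

Without strict positivity, extension can fail at every fibre
(Proposition~\ref{prop:everyfibre}).

The closest earlier results are of two kinds. Those of the first kind give
exact extension when the ambient class is positive. Coman, Guedj and Zeriahi
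\cite{CGZ} treat all semipositive metrics on an ample bundle. Collins and
Tosatti \cite{CT}, and Ning, Pang, Sun, Wang and Zhou \cite{NPSWZ}, treat
K\"ahler currents in a K\"ahler class. Hisamoto \cite{His} and Matsumura
\cite{Mat} relate metric extension to $L^2$ extension and to restricted
volumes, and give counterexamples for bundles that are not ample.

Results of the second kind concern adjoint bundles and give an inequality as
in (a). They grew out of the work of Siu \cite{Siu} and P\u{a}un \cite{Pau};
see Tsuji \cite{Tsu} and Berndtsson--P\u{a}un \cite{BP12}. They were recently
established for K\"ahler families by Li, P\u{a}un, Wang and Zhou \cite{LPWZ}
and by Qing, Zhou and Zhu \cite{QZZ}.

When $L=K$ and $X_0$ has a good minimal model, an exact extension without the
estimate can be obtained by combining \cite{CGZ} with the invariance of
plurigenera. This does not give the twisted statement, because the bundles in
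Theorem~\ref{thm:adjoint} need not be abundant. For example, let $N$ be a
nontorsion line bundle of degree zero on an elliptic curve. On
$\PP(\OO\oplus N)$ the bundle $-K=K+(-2K)$ has a smooth semipositive metric,
but each of its multiples has only one section up to scale. We do not prove
the twisted statement for nonprojective K\"ahler families.

Our proof obtains the equality in \eqref{eq:main} from the sharpness of the
estimate. The densities
\begin{equation}\label{eq:densities}
 c_\delta(t)=\frac\delta\pi\,|t|^{2\delta-2},\qquad 0<\delta\leq1,
\end{equation}
have mass one on $\D$ and concentrate at the origin as $\delta\to0$. For each
convex combination $c$ of them we find a psh weight $\Phi$ with
$\Phi|_{X_0}\geq\varphi$ and
$\int_{\cX}e^{\Phi-\psi}c\leq\int_{X_0}e^{\varphi-\psi}$. This step combines
known methods: the optimal $L^2$ theorem \cite{GZ,ZZ}, the $L^{2/m}$
iteration of Berndtsson--P\u{a}un \cite{BP10} (see also \cite{PT,Cao}), and
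Demailly's approximation by Bergman kernels. The weights
\eqref{eq:densities} were used for $L^2$ extension by Berndtsson \cite{Ber}.
The new step is a separation argument that produces \emph{one} weight $\Phi$
satisfying the estimates for a sequence $\delta\to0$. In the limit
$\int_{X_0}e^{\Phi-\psi}\leq\int_{X_0}e^{\varphi-\psi}$, and this forces
$\Phi|_{X_0}=\varphi$.

Section~\ref{sec:criterion} carries out this argument for K\"ahler families.
Section~\ref{sec:proofs} constructs the required sections on the central
fibre and proves Theorems~\ref{thm:adjoint} and~\ref{thm:criterion}.
Section~\ref{sec:volume} proves Theorem~\ref{thm:volume}, and
Section~\ref{sec:examples} gives the two examples.

\section{An adjoint criterion for exact extension}\label{sec:criterion}

Throughout this section $p\colon\cX\to\D$ is a family with K\"ahler total
space. We put $\ddc=\frac{i}{2\pi}\partial\bar\partial$. For a finite tuple
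$s=(s_i)$ of sections of a line bundle, $|s|^2=\sum_i|s_i|^2$ is computed in
local frames. Thus $\log|s|^2$ is a psh weight on that bundle if $s\neq0$.

An \emph{admissible density} is a finite convex combination
$c=\sum_jw_jc_{\delta_j}$ of the functions \eqref{eq:densities}, regarded as
a function on $\cX$. It is locally integrable and bounded below by a positive
constant.

\begin{lemma}[Optimal $L^2$ extension; Guan--Zhou, Zhou--Zhu]\label{lem:OT}
Let $\phi$ be a psh weight on a line bundle $M$ over $\cX$, and let $c$ be an
admissible density. Every $s\in H^0(X_0,K_{X_0}+M_0)$ with
$\int_{X_0}|s|^2e^{-\phi}<\infty$ has an extension $S\in H^0(\cX,K+M)$ with
\[
 \int_{\cX}|S|^2e^{-\phi}\,c\leq\int_{X_0}|s|^2e^{-\phi}.
\]
\end{lemma}

\begin{proof}
The manifold $\cX$ is weakly pseudoconvex and K\"ahler. For the function $t$,
\cite[Theorem~1.1]{ZZ} states the following; the Stein case is in \cite{GZ}.
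Let $R$ be a smooth, positive, decreasing function on $(-\infty,0]$ such that
$1/R$ is integrable and $e^\tau R(\tau)$ is bounded. Then $s$ has an
extension with
\[
 \int_{\cX}\frac{|S|^2e^{-\phi}}{|t|^2R(\log|t|^2)}
 \leq\pi\int_{-\infty}^0\frac{d\tau}{R(\tau)}\;\int_{X_0}|s|^2e^{-\phi}.
\]
Take $1/R(\tau)=\sum_jw_j\delta_je^{\delta_j\tau}$. The hypotheses hold
because $0<\delta_j\leq1$. Moreover $\int_{-\infty}^0d\tau/R=1$ and
$1/(|t|^2R(\log|t|^2))=\pi c$.
\end{proof}

We shall pass to a limit three times, using the following standard fact.

\begin{lemma}\label{lem:compactness}
Let $\theta$ be a smooth closed semipositive $(1,1)$-form on $\cX$, and let
$\varphi$ be a psh weight on $L_0$. Let $\Phi_j$ be quasi-psh weights on $L$
with $\ddc\Phi_j\geq-\varepsilon_j\theta$, where $\varepsilon_j\to0$. Suppose
that $e^{\Phi_j}$ is bounded in $L^1_{\mathrm{loc}}$ and that
$\liminf_j\Phi_j\geq\varphi$ almost everywhere on $X_0$. Then a subsequence
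converges almost everywhere on $\cX$ to a psh weight $\Phi$ with
$\Phi|_{X_0}\geq\varphi$.
\end{lemma}

\begin{proof}
After adding $\varepsilon_j$ times a local potential of $\theta$, the
functions $\Phi_j$ are psh. The submean inequality for their exponentials
bounds them above, locally uniformly. They do not tend locally uniformly to
$-\infty$, by the assumption on $X_0$. Since $\cX$ is connected, a
subsequence converges in $L^1_{\mathrm{loc}}$ and almost everywhere to a psh
weight $\Phi$. Along this subsequence $\limsup_j\Phi_j\leq\Phi$ at
\emph{every} point \cite[Theorems~3.2.12 and~3.2.13]{Hor}. Hence
$\Phi\geq\varphi$ almost everywhere on $X_0$. Both sides are psh on $X_0$, so
the inequality holds everywhere there.
\end{proof}

\begin{lemma}[Weights defined by sections]\label{lem:sections}
Let $L$ be a $\QQ$-line bundle with $mL$ a line bundle, and let $\psi$ be a
psh weight on $L-K$. Let $s\neq0$ be a tuple of sections of $mL_0$ which
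extend to $\cX$. Put $\varphi=\frac1m\log|s|^2$ and suppose that
$I=\int_{X_0}e^{\varphi-\psi}$ is finite. Then for each admissible density
$c$ there is a psh weight $\Phi$ on $L$ with
\[
 \Phi|_{X_0}\geq\varphi,\qquad \int_{\cX}e^{\Phi-\psi}c\leq I.
\]
\end{lemma}

\begin{proof}
We construct extensions $S_k$ of the tuple $s$ and put
$\Phi_k=\frac1m\log|S_k|^2$. Let $S_0$ be any extension. Given $S_k$, the
weight $(m-1)\Phi_k+\psi$ on $mL-K$ is psh, and
\[
 \int_{X_0}|s|^2e^{-(m-1)\Phi_k-\psi}=I.
\]
Lemma~\ref{lem:OT}, applied to each entry of $s$, gives $S_{k+1}$ with
\begin{equation}\label{eq:step}
 \int_{\cX}e^{m\Phi_{k+1}-(m-1)\Phi_k-\psi}\,c\leq I.
\end{equation}

Choose a smooth weight $\chi_0$ on $L-K$ so large that
$\int_{\cX}e^{\Phi_0-\chi_0}c\leq I$, and put
$\chi_{k+1}=\frac1m\psi+(1-\frac1m)\chi_k$. Then
\[
 \Phi_{k+1}-\chi_{k+1}
 =\tfrac1m\bigl(m\Phi_{k+1}-(m-1)\Phi_k-\psi\bigr)
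  +\bigl(1-\tfrac1m\bigr)(\Phi_k-\chi_k).
\]
H\"older's inequality and \eqref{eq:step} show inductively that
$\int_{\cX}e^{\Phi_k-\chi_k}c\leq I$ for all $k$. The $\chi_k$ are convex
combinations of $\chi_0$ and $\psi$. They are therefore locally uniformly
bounded above, and they converge almost everywhere to $\psi$. Thus
$e^{\Phi_k}$ is bounded in $L^1_{\mathrm{loc}}$. Since
$\Phi_k|_{X_0}=\varphi$, Lemma~\ref{lem:compactness} and Fatou's lemma give
the result.
\end{proof}

A limit of weights can have a strictly larger restriction than the limit of
their restrictions. The next lemma lets us exclude this.

\begin{lemma}\label{lem:trace}
If $\Phi$ and $\psi$ are psh weights on $L$ and $L-K$, and neither is
identically $-\infty$ on $X_0$, then
\[
 \int_{X_0}e^{\Phi-\psi}\leq
 \liminf_{\delta\to0}\int_{\cX}e^{\Phi-\psi}c_\delta .
\]
\end{lemma}

\begin{proof}
Let $Q_1,\dots,Q_l$ be disjoint compact subsets of $X_0$, each contained in a
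chart with coordinates $(z,t)$ on which $L$ is trivial. For small $\rho>0$
the sets $Q_i\times\{|t|<\rho\}$ are disjoint in $\cX$. Put
$\psi_\rho(z)=\sup_{|t|\leq\rho}\psi(z,t)$. The function $e^{\Phi(z,\cdot)}$
is subharmonic, and $c_\delta$ is radial with mass $\rho^{2\delta}$ on
$\{|t|<\rho\}$. Hence
\[
 \int_{\cX}e^{\Phi-\psi}c_\delta\geq
 \rho^{2\delta}\sum_i\int_{Q_i}e^{\Phi(z,0)-\psi_\rho(z)}\,d\lambda(z).
\]
Let $\delta\to0$ and then $\rho\to0$. By upper semicontinuity $\psi_\rho$
decreases to $\psi(\cdot,0)$, so the lower limit is at least
$\sum_i\int_{Q_i}e^{\Phi-\psi}$. The supremum of these sums over all choices
of the $Q_i$ is $\int_{X_0}e^{\Phi-\psi}$.
\end{proof}

\begin{proposition}[Exact extension criterion]\label{prop:criterion}
Let $\psi$ be a psh weight on $L-K$, and let $\varphi$ be a psh weight on
$L_0$ with $I=\int_{X_0}e^{\varphi-\psi}<\infty$. Let $A$ be a line bundle on
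$\cX$, possibly trivial, with a smooth psh weight $\phi_A$. Suppose that for
a sequence of integers $m\to\infty$ there are nonzero tuples $s_m$ of
sections of $(mL+A)|_{X_0}$ which extend to $\cX$, and that the weights
$\varphi_m=\frac1m(\log|s_m|^2-\phi_A)$ satisfy
\begin{equation}\label{eq:approximation}
 \liminf_m\varphi_m\geq\varphi\ \text{ almost everywhere},\qquad
 \limsup_m\int_{X_0}e^{\varphi_m-\psi}\leq I.
\end{equation}
Then there is a psh weight $\Phi$ on $L$ satisfying \eqref{eq:main}.
\end{proposition}

\begin{proof}
Let $\mathcal P$ be the convex set of psh weights $\Phi$ on $L$ with
$\Phi|_{X_0}\geq\varphi$.

\emph{Step 1: one density.} Fix an admissible density $c$. For large $m$,
apply Lemma~\ref{lem:sections} to the $\QQ$-line bundle $L+A/m$, the weight
$\psi+\phi_A/m$ and the tuple $s_m$. Subtracting $\phi_A/m$ from the result
gives a weight $\Phi_m$ on $L$ with
\[
 \ddc\Phi_m\geq-\tfrac1m\ddc\phi_A,\qquad \Phi_m|_{X_0}\geq\varphi_m,\qquad
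 \int_{\cX}e^{\Phi_m-\psi}c\leq\int_{X_0}e^{\varphi_m-\psi}.
\]
By \eqref{eq:approximation}, Lemma~\ref{lem:compactness} and Fatou's lemma,
there is $\Phi\in\mathcal P$ with $\int_{\cX}e^{\Phi-\psi}c\leq I$.

\emph{Step 2: a sequence of densities.} For $j\geq1$ put
$N_j(\Phi)=\int_{\cX}e^{\Phi-\psi}c_{1/j}$. These are convex functions on
$\mathcal P$ with values in $[0,\infty]$. For $k\geq1$ let
\[
 \mathcal D_k=\{y\in\RR^k:\text{ some }\Phi\in\mathcal P
 \text{ has }N_j(\Phi)\leq y_j\text{ for }1\leq j\leq k\}.
\]
This is a convex subset of $\RR^k_{\geq0}$, stable under increasing the
coordinates. It is nonempty by Step~1.

We claim that $(I,\dots,I)$ lies in its closure. Otherwise there is
$w\in\RR^k$ with
\[
 \inf_{y\in\mathcal D_k}\sum_jw_jy_j>I\sum_jw_j .
\]
All $w_j$ are nonnegative, since the coordinates of $y$ can be increased.
Since $\mathcal D_k\subset\RR_{\geq0}^k$, the strict inequality survives a
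small increase of every $w_j$. We may therefore assume that $w_j>0$ and
$\sum_jw_j=1$. Step~1 with $c=\sum_jw_jc_{1/j}$ gives $\Phi\in\mathcal P$
with $\sum_jw_jN_j(\Phi)\leq I$. The vector $(N_j(\Phi))_{j\leq k}$ then
belongs to $\mathcal D_k$ and violates the inequality. This proves the claim.

Choose $\Phi^{(k)}\in\mathcal P$ with $N_j(\Phi^{(k)})\leq I+1/k$ for
$j\leq k$. The bound on $N_1$ allows us to use Lemma~\ref{lem:compactness}
once more. By Fatou's lemma the limit $\Phi\in\mathcal P$ satisfies
\begin{equation}\label{eq:all}
 N_j(\Phi)\leq I\qquad\text{for every }j\geq1.
\end{equation}

\emph{Step 3: the restriction.} The case $j=1$ of \eqref{eq:all} is the
estimate in \eqref{eq:main}. Letting $j\to\infty$ and using
Lemma~\ref{lem:trace}, we get
\[
 \int_{X_0}e^{\Phi-\psi}\leq\int_{X_0}e^{\varphi-\psi}<\infty .
\]
Since $\Phi\geq\varphi$ on $X_0$, the two weights agree almost everywhere on
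$X_0$. They are psh there, so they agree everywhere.
\end{proof}

\section{Approximation by sections and proofs of Theorems A and B}
\label{sec:proofs}

\subsection{Projective families}

We use the lower bound in Demailly's approximation theorem
\cite[Chapter~13]{Dem}.

\begin{lemma}[Uniform Bergman bound]\label{lem:bergman}
Let $X$ be a projective manifold of dimension $n$, and let $H$ be a line
bundle with a smooth weight $\phi_H$ of positive curvature. For every
sufficiently large $a\geq n+1$, put $A=aH$ and $\phi_A=a\phi_H$. There is a
smooth weight $\kappa$ on $K_X$ with the following property. If $\phi$ is a
psh weight on any line bundle $B$, and $s$ is an orthonormal basis of
$H^0(X,(K_X+B+A)\otimes\cI(\phi))$ for the squared norm
$\int_X|\cdot|^2e^{-\phi-\phi_A}$, then
\[
 \log|s|^2\geq\kappa+\phi+\phi_A .
\]
\end{lemma}

\begin{proof}
Fix a smooth weight $\kappa_0$ on $K_X$ and a point $x$ with
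$\phi(x)>-\infty$. The local Ohsawa--Takegoshi theorem extends a nonzero
vector at $x$ to a coordinate ball of fixed size, with a uniform $L^2$ bound.
Cut this extension off and correct it by H\"ormander's theorem, adding to the
weight a cut-off of $n\log|z-x|^2$. For large $a$, independent of $x$, $B$
and $\phi$, the total curvature is at least $\ddc\phi_H$. The correction
vanishes at $x$. We obtain a global section $u$ with $u(x)\neq0$ and
\[
 \int_X|u|^2e^{-\phi-\phi_A}\leq
 C\,\bigl(|u|^2e^{-\kappa_0-\phi-\phi_A}\bigr)(x),
\]
where $C$ is also independent of $x$, $B$ and $\phi$. The extremal property
of $|s|^2$ gives the assertion with $\kappa=\kappa_0-\log C$.
\end{proof}

For a projective family we apply the lemma to $X_0$. The bundle $A$ and its
weight $\phi_A$ are then defined on $\cX$.

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Clearly (c) implies (a).

Assume (a). By properness, $\Psi$ is defined over a smaller disc. A section
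as in (b) is square integrable on $X_0$ for the psh weight
$(m-1)\Psi+\psi+\phi_A$ on $mL+A-K$. By Lemma~\ref{lem:OT} it extends over
the smaller disc. The coherent sheaf $p_*\OO(mL+A)$ is globally generated on
$\D$. Near $X_0$ the extension is therefore a combination of global sections
with coefficients holomorphic in $t$. Evaluating these coefficients at $0$
gives an extension to $\cX$. This proves (b).

Assume (b), and put $I=\int_{X_0}e^{\varphi-\psi}$. Apply
Lemma~\ref{lem:bergman} to the weight $(m-1)\varphi+\psi|_{X_0}$ on
$mL_0-K_{X_0}$. Let $s_m$ be the resulting basis, $d_m$ its cardinality, and
$\varphi_m=\frac1m(\log|s_m|^2-\phi_A)$. Then
\[
 \varphi_m\geq\bigl(1-\tfrac1m\bigr)\varphi+\tfrac1m(\psi+\kappa),\qquad
 \int_{X_0}e^{m\varphi_m-(m-1)\varphi-\psi}=d_m .
\]
The first relation gives $\liminf_m\varphi_m\geq\varphi$ almost everywhere.
The second relation and H\"older's inequality give
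\[
 \int_{X_0}e^{\varphi_m-\psi}\leq d_m^{1/m}I^{1-1/m}.
\]
Since $d_m=O(m^n)$, the right side tends to $I$. The sections $s_m$ extend by
(b), so Proposition~\ref{prop:criterion} gives (c).
\end{proof}

For the bundles of Theorem~\ref{thm:adjoint}, condition (b) follows from the
twisted form of Siu's theorem. It is due to P\u{a}un \cite{Pau}, Claudon
\cite{Cla} and Demailly \cite[\S6]{DemICM}; see also
\cite[Theorem~1.1]{QZZ}.

\begin{lemma}[Twisted pluricanonical extension]\label{lem:siu}
Let $M_1,\dots,M_m$ be line bundles on a projective family, with psh weights
$\phi_j$ such that each $e^{-\phi_j}$ is locally integrable on $X_0$. Then
every section of $mK+\sum_jM_j$ over $X_0$ extends to $\cX$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:adjoint} for projective families]
The integral $\int_{X_0}e^{\varphi-\psi}$ is finite, because $\varphi$ is
locally bounded above. If $mL$ is a line bundle, so is $mG$. Apply
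Lemma~\ref{lem:siu} with
\[
 M_1=F+mG+A,\qquad M_2=\dots=M_m=F,
\]
equipped with the given weights. Every section of $mL+A$ over $X_0$ extends.
Thus (b) holds, and Theorem~\ref{thm:criterion} gives \eqref{eq:main}.
\end{proof}

\subsection{K\"ahler families}

A good minimal model of $X_0$ provides a bimeromorphic map
$X_0\dashrightarrow X'$ whose inverse contracts no divisor, where $X'$ is
compact, has canonical singularities, and has semiample canonical divisor. We
use only these properties.

\begin{proof}[Proof of the last assertion of Theorem~\ref{thm:adjoint}]
Choose $k$ with $kK_{X'}=f^*\OO_Y(1)$, where $f\colon X'\to Y\subset\PP^N$
has connected fibres and $Y$ is normal. The homogeneous coordinates give a
tuple $\sigma$ of sections of $kK_{X_0}$.

Let $\varphi$ be a psh weight on $K_{X_0}$. It induces a psh weight on
$K_{X'}$ outside a set of codimension two, hence on all of $X'$ by normality.
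In a frame pulled back from $Y$, the weight $k\varphi$ is constant on the
fibres of $f$. It therefore descends to a psh weight on $\OO_Y(1)$ over a
Zariski open set. That weight is locally bounded above on $Y$, since $f$ is
proper, and so extends to $Y$. By \cite[Theorem~B]{CGZ}, every psh weight on
$\OO_Y(1)$ is the restriction of a psh weight on $\OO_{\PP^N}(1)$. Regard
such an extension as a logarithmically homogeneous psh function $u$ on
$\CC^{N+1}$. Then $k\varphi=u(\sigma)$ almost everywhere on $X_0$.

There are tuples $P_j$ of homogeneous polynomials of degree $j$ such that
$\frac1j\log|P_j|^2$ is locally uniformly bounded above and converges to $u$
at every point. This is Demailly's approximation on $\PP^N$: the lower bound
is Lemma~\ref{lem:bergman}, and the upper bound is the submean inequality.
Put $s_{jk}=P_j(\sigma)$. These pluricanonical sections extend to $\cX$ by
\cite[Theorem~1.2]{LPWZ}. By dominated convergence they satisfy
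\eqref{eq:approximation} with $A$ trivial and $\psi=\phi_A=0$.
Proposition~\ref{prop:criterion} completes the proof.
\end{proof}

\section{Strictly positive metrics and proof of Theorem C}\label{sec:volume}

Let the family be projective and let $B$ be a $\QQ$-line bundle. All indices
$k$ below are multiples of a fixed integer that makes $B$ a line bundle. Let
$V_k\subset H^0(X_0,kB_0)$ be the space of sections that extend to $\cX$.
The sheaf $p_*\OO(kB)$ is locally free, and its rank is $\dim V_k$. By
semicontinuity,
\begin{equation}\label{eq:rank}
 \dim V_k\leq h^0(X_t,kB_t),
\end{equation}
with equality for $t$ outside a discrete set.

\begin{lemma}\label{lem:volume}
Suppose that $B_0$ is big and that $\vol(B_0)\leq\vol(B_t)$ for all $t$. Let
$s\neq0$ be a tuple of sections of $kB_0$. Then there is a psh weight
$\Theta$ on $K+kB+A$ over $\cX$ with
\[
 \Theta|_{X_0}\geq\log|s|^2+\kappa+\phi_A-C .
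\]
\end{lemma}

\begin{proof}
By \eqref{eq:rank} at a very general point, the graded linear series
$V_\bullet$ has the same volume as $B_0$. Let $\mathfrak v_l$ and
$\mathfrak b_l$ be the base ideals of $V_l$ and $|lB_0|$. Let
$v=\operatorname{ord}_E$ be a divisorial valuation, and choose an admissible
flag beginning with $E$ on a smooth model of $X_0$. The Okounkov bodies
\cite{LM} satisfy $\Sigma(V_\bullet)\subset\Sigma(B_0)$. Counting lattice
points gives
\[
 \vol(V_\bullet)\leq n!\,|\Sigma(V_\bullet)|\leq n!\,|\Sigma(B_0)|=\vol(B_0).
\]
The two convex bodies have the same positive volume and therefore coincide.
Comparing the minima of their first coordinates, we obtain
\begin{equation}\label{eq:valuations}
 \inf_l\frac{v(\mathfrak v_l)}l=\inf_l\frac{v(\mathfrak b_l)}l .
\end{equation}

Let $\cJ_k$ be the asymptotic multiplier ideal of $\mathfrak v_\bullet$ with
exponent $k$. Subadditivity gives $\mathfrak v_{kl}\subset\cJ_k^{\,l}$ for
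every $l$ \cite[Theorems~11.1.19 and~11.2.3]{Laz}. With
\eqref{eq:valuations} this yields $v(\cJ_k)\leq v(\mathfrak b_k)$ for every
$v$. Hence $\mathfrak b_k$ lies in the integral closure of $\cJ_k$.

For large and divisible $l$, let $T$ be a tuple of sections of $klB$ on $\cX$
that restricts to a basis of $V_{kl}$. Then
$\cJ_k=\cI\bigl(\frac1l\log|T|^2|_{X_0}\bigr)$. Since $H$ is very ample on
$X_0$ and $a\geq n+1$, Nadel vanishing and Castelnuovo--Mumford regularity
show that $(K+kB+A)|_{X_0}\otimes\cJ_k$ is globally generated
\cite[Proposition~9.4.26]{Laz}. A tuple of generators extends to a tuple $S$
on $\cX$, by Lemma~\ref{lem:OT} with the weight $\frac1l\log|T|^2+\phi_A$.
The entries of $s$ are integral over $\cJ_k$, so $|s|\leq C'|S|$ locally on
$X_0$. Take $\Theta=\log|S|^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:volume}]
Assume (i), and let $\ddc\varphi\geq\varepsilon\omega$. Choose rational
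numbers $\varepsilon'\leq\varepsilon_1<\varepsilon_2<\varepsilon$. Put
\[
 B=L-\varepsilon_2H,\qquad \phi=\varphi-\varepsilon_2\phi_H,\qquad
 \eta=\varepsilon_2-\varepsilon_1 .
\]
The curvature of $\phi$ is a K\"ahler current, so $B_0$ is big. For large
$k$ the weight $k\phi-\kappa-\phi_A$ is psh. Lemma~\ref{lem:bergman} then
gives a tuple $s$ of sections of $kB_0$ with $\log|s|^2\geq k\phi$. Let
$\Theta$ be given by Lemma~\ref{lem:volume}.

Fix a smooth extension of $\kappa$ to a weight on $K$, and set
\begin{align*}
 \widetilde L&=k(L-\varepsilon_1H),&
 \widetilde\varphi&=k(\varphi-\varepsilon_1\phi_H),\\
 \Psi&=\Theta-\kappa-\phi_A+k\eta\phi_H,& \psi&=\Psi-\kappa .
\end{align*}
If $k$ was chosen large enough, $k\eta\omega$ dominates the curvatures of
$\kappa+\phi_A$ and $2\kappa+\phi_A$ over $\{|t|<1/2\}$. There $\Psi$ and
$\psi$ are psh weights on $\widetilde L$ and $\widetilde L-K$. On $X_0$ we
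have $\Psi\geq\widetilde\varphi-C$, and hence
$e^{\widetilde\varphi-\psi}\leq e^{C+\kappa}$ is integrable.
Theorem~\ref{thm:criterion}, applied over this smaller disc, gives an exact
extension $\widetilde\Phi$ of $\widetilde\varphi$. The weight
$\Phi=\widetilde\Phi/k+\varepsilon_1\phi_H$ proves (ii).

Conversely, assume (ii). Let $\varepsilon>0$ be rational and put
$B=L-\varepsilon H$. We may suppose that $B_0$ is big, since otherwise its
volume is zero. Choose $q$ such that $qB$ is a line bundle and $qB_0-H_0$ has
a nonzero section $e$. Let $\phi_{\min}$ be a psh weight with minimal
singularities on $B_0$. For an integer $r\geq2$ put
\[
 \phi=\bigl(1-\tfrac1r\bigr)\phi_{\min}
      +\tfrac1{rq}\bigl(\phi_H+\log|e|^2\bigr).
\]
Then $\ddc\phi\geq\omega/(rq)$. Applying (ii) to $\phi+\varepsilon\phi_H$
shows that $\phi$ extends to a psh weight on $B$ near $X_0$.

Let $m=rqj$ with $j$ large, and choose $0\neq g\in H^0(X_0,K_{X_0}+jH_0)$.
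For every $s\in H^0(X_0,(r-1)qjB_0)$, the section $se^jg$ of $K_{X_0}+mB_0$
is square integrable for the weight $m\phi$. It extends near $X_0$ by
Lemma~\ref{lem:OT}. Thus the rank of $p_*\OO(K+mB)$ is at least
$h^0(X_0,(r-1)qjB_0)$, and for every $t$
\[
 h^0(X_t,K_{X_t}+mB_t)\geq h^0\bigl(X_0,(1-\tfrac1r)mB_0\bigr).
\]
Letting $j\to\infty$ gives $\vol(B_t)\geq(1-1/r)^n\vol(B_0)$. Letting
$r\to\infty$ proves (i).

Finally, consider the countably many pairs $(\varepsilon,k)$ with
$\varepsilon$ rational. For $t$ outside a countable set, equality holds in
\eqref{eq:rank} for all of them, with $B=L-\varepsilon H$. At such a point
every function in (i) attains its minimum.
\end{proof}

\section{Two examples on the hypotheses}\label{sec:examples}

The first example shows that extension up to singularity type is in general
weaker than exact extension.

\begin{proposition}\label{prop:domination}
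There are a projective family of rational surfaces, a psh weight $\Psi$ on a
line bundle $L$, and a psh weight $\varphi$ on $L_0$ with
$\varphi=\Psi|_{X_0}+O(1)$, such that $\varphi$ has no exact extension to any
neighbourhood of $X_0$.
\end{proposition}

\begin{proof}
Let $P$ be the quotient of $(\CC^2\setminus0)\times(\CC^3\setminus0)$ by
\[
 (x,y;a,b,w)\sim(\lambda x,\lambda y;\mu a,\mu b,\lambda^2\mu w),
 \qquad \lambda,\mu\in\CC^* .
\]
The hypersurface $\cX=\{ax^2+by^2=tw\}\subset P\times\D$ is a $\PP^1$-bundle
over $\PP^1\times\D$. Let $L$ be the line bundle of which $a$ and $b$ are
sections, and put $\Psi=\log(|a|^2+|b|^2)$. On $X_0$ we have
$(a,b)=\sigma\cdot(y^2,-x^2)$ for a section $\sigma$ vanishing on the curve
$\{a=b=0\}$. The psh weight
\[
 \varphi=\log|\sigma|^2+2\log\bigl(|x|^2+|x+y|^2\bigr)
\]
differs from $\Psi|_{X_0}=\log|\sigma|^2+\log(|x|^4+|y|^4)$ by a bounded
function. That function is not invariant under the involution
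$\iota\colon x\mapsto-x$ of $\cX$.

Let $\Phi$ be a psh weight on $L$ over a small disc. For $t\neq0$, the
coordinates $([x:y],[a:b])$ identify $X_t$ with $\PP^1\times\PP^1$. The
function $u=\Phi-\Psi$ is constant, possibly $-\infty$, on each curve
$[a:b]=\mathrm{const}$ in $X_t$. These curves are preserved by $\iota$, so
$u\circ\iota=u$ off $X_0$. Both sides are quasi-psh on the complement of
$\{a=b=0\}$, so they agree at every point of that complement. Hence
$\Phi|_{X_0}\neq\varphi$.
\end{proof}

The second example shows that the last assertion of Theorem~\ref{thm:volume}
needs strict positivity.

\begin{proposition}\label{prop:everyfibre}
There are a projective family of ruled surfaces and an effective line bundle
$L$ such that every $L_t$ has a smooth psh weight, but no psh weight on $L$
near any fibre $X_t$ has locally bounded restriction to $X_t$.
\end{proposition}

\begin{proof}
Let $\cX$ be the quotient of $\CC^*\times\PP^1\times\D$ by
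$(z,w,t)\mapsto(2z,e^tw,t)$. This is the projectivization of a rank two
bundle on $E\times\D$, where $E=\CC^*/2^{\mathbf Z}$. Let $L$ be the line
bundle of the divisor $\{w=\infty\}$. The function
\[
 \ell=\log|w|^2-\frac{\operatorname{Re}t}{\log2}\,\log|z|^2
\]
is invariant. In the frame given by the canonical section,
$\log(1+e^\ell)$ defines a smooth weight on $L$ which is psh on every fibre.

Suppose that a psh weight on $L$ over a disc $D\ni t_0$ has locally bounded
restriction to $X_{t_0}$. In the same frame it is an invariant psh function
$u$ on $\CC^*\times\CC\times D$. At $t=t_0$ it satisfies
$u\geq\log(1+e^\ell)-C\geq\ell/2-C$. Replacing $u$ by its maximum over the
rotations of $w$, we may assume that it depends on $w$ only through $|w|$.
By Kiselman's minimum principle \cite{Kis},
\[
 g(z,t)=\inf_{w\neq0}\bigl(u-\tfrac12\log|w|^2\bigr)
\]
is psh, and it is finite at $t=t_0$. The function
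\[
 g+\frac{\operatorname{Re}t}{2\log2}\,\log|z|^2=\inf_{w\neq0}(u-\ell/2)
\]
descends to $E\times D$ and is subharmonic or $-\infty$ on each $E\times\{t\}$.
It therefore depends only on $t$. Consequently
$\partial_z\partial_{\bar z}g=0$ and
$\partial_z\partial_{\bar t}g=-1/(4z\log2)\neq0$ as distributions. This
contradicts the positivity of $\ddc g$.
\end{proof}

\section*{AI Declaration}

This paper was written by Claude (Anthropic). Its proofs have not been
formally verified.

\end{document}
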